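\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}

\title[Conservative saddles]{Conservative saddles: sliding of separatrices and Morse--Smale approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study vector fields on a closed surface, orientable or not, whose singularities are non-degenerate and whose saddles have zero divergence. We show that Morse--Smale vector fields are open and dense among them in the $C^2$ topology. The same holds in the $C^r$ topology, for every $r\le\infty$, when the divergence vanishes to the corresponding order, and in particular for flows which preserve area near their saddles. This proves the conservative case of the Peixoto--Wallwork conjecture in every genus. The main tool is a smooth perturbation which moves the separatrices of such a saddle without changing the holonomy along nearby orbits. The conjecture remains open for saddles with non-zero divergence.
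\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This article deals with vector fields on a closed connected surface $M$, possibly non-orientable, whose saddles have zero divergence. Our subject is their approximation by Morse--Smale vector fields.

We write $\fX^r(M)$ for the space of $C^r$ vector fields, where $r$ is a positive integer or $\infty$. A vector field on $M$ is \emph{Morse--Smale} if it has finitely many singularities and closed orbits, all of them hyperbolic, it has no saddle connection, and every $\alpha$- or $\omega$-limit set is a singularity or a closed orbit (see \cite[Chapter 4]{PM}). These vector fields form an open set. Peixoto \cite{Pe} proved that this set is dense in $\fX^r(M)$ when $M$ is orientable. The \emph{Peixoto--Wallwork conjecture} (see \cite{GP2}) asserts the same for non-orientable surfaces. It holds for $r=1$ by the work of Pugh \cite{Pu}. It also holds for every $r$ on the projective plane, the Klein bottle and the torus with a cross-cap \cite{Ma,G}. For $r\ge2$ and genus at least four it is open.

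We prove the conjecture in the following case.

\begin{main}\label{main.A}
Consider the $C^2$ vector fields on $M$ whose singularities are non-degenerate and whose saddles have zero divergence. In this set, the Morse--Smale vector fields are open and dense for the $C^2$ topology.
\end{main}

The difficulty on a non-orientable surface is that returns to a transversal may reverse orientation. The pushes produced by Peixoto's twist perturbation then have different signs and may cancel. Gutierrez and Pires \cite{GP1} showed that a twist can indeed leave a transitive flow unchanged up to topological equivalence. In \cite{GP2} they obtained $C^r$ closing and connecting results on all surfaces when the return map is contracting. At the other extreme, flows which preserve area globally can be studied through measured foliations; see Danthony and Nogueira \cite{DN}. Zero divergence at the saddles is the hypothesis in Lloyd's closing lemma \cite{L}, which concerns the torus and rotation numbers of bounded type.

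Theorem~\ref{main.A} requires no contraction, no invariant area and no arithmetic condition. Sinks and sources are allowed. The return maps are non-linear interval exchanges with flips, and maps of this kind may have wandering intervals even when they are affine \cite{GLP}.

Theorem~\ref{main.A} is the case $r=2$ of a statement valid in every regularity. For finite $r$, call a saddle $\sigma$ of $X\in\fX^r(M)$ \emph{$r$-conservative} if there is a smooth area form $\Omega$ near $\sigma$ such that $\dv_\Omega X$ and its derivatives of order at most $r-1$ vanish at $\sigma$. Call it $\infty$-conservative if it is $r$-conservative for every finite $r$. Let $\fX^r_c(M)$ be the set of $X\in\fX^r(M)$ with non-degenerate singularities and only $r$-conservative saddles.

\begin{main}\label{main.B}
For every $1\le r\le\infty$, the Morse--Smale vector fields are open and dense in $\fX^r_c(M)$. In particular, a $C^\infty$ vector field with non-degenerate singularities which preserves an area form near each saddle is a $C^\infty$ limit of Morse--Smale vector fields.
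\end{main}

The perturbation used in the proof also gives a local connecting lemma. Here nothing is assumed about the other singularities.

\begin{main}\label{main.C}
Suppose that $X\in\fX^\infty(M)$ preserves an area form near a saddle $\sigma$, and that $\sigma\in\omega(v)$ for an unstable separatrix $v$ of another saddle. Let $V$ be a neighborhood of $\sigma$. Then $X$ is a $C^\infty$ limit of vector fields which agree with $X$ outside $V$ and for which $v$ is a saddle connection ending at $\sigma$.
\end{main}

These results fall short of the full conjecture, since they say nothing about recurrence through saddles of non-zero divergence. Remark~\ref{r.limit} explains where the method stops.

Divergence also plays a role in Yang's study of Cherry flows \cite{Y}. There the divergence at the saddle decides which perturbations are available. Liouville's formula converts divergence into transverse expansion, and orbits of almost zero divergence can be modified at a small $C^1$ cost. Here we perturb near the saddle itself. When the divergence vanishes near a saddle, the passage past it is the identity in suitable coordinates, so the holonomy does not record where the separatrices are. They can therefore be moved by a $C^\infty$ small perturbation with no effect on the holonomy, and there are no pushes left to cancel.

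We call this perturbation \emph{sliding}. It is a non-linear counterpart of the rel deformations of translation surfaces (see for instance \cite{HW}). The induction on stabilized separatrices and the twist are taken from Peixoto's proof, as presented in \cite[Chapter 4]{PM}.

\section{Preliminary}

\subsection{Limit sets}

We use the following classical facts about a smooth vector field on $M$ with hyperbolic singularities. A \emph{limit set} is the $\alpha$- or $\omega$-limit set of an orbit.

\begin{itemize}
\item[(L1)] Every minimal set is a singularity, a closed orbit, or the whole of $M$. In the last case $M$ is a torus (Schwartz \cite{S}).
\item[(L2)] A limit set which contains a sink, a source or a closed orbit is equal to it.
\item[(L3)] A limit set which contains a saddle, and is not reduced to it, contains a stable and an unstable separatrix of that saddle.
\end{itemize}
We also use the Kupka--Smale theorem: smooth vector fields whose singularities and closed orbits are all hyperbolic are dense in $\fX^r(M)$. See \cite{PM}.

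\begin{definition}
An unstable separatrix is \emph{stabilized} if its $\omega$-limit set is a hyperbolic attracting singularity or closed orbit. A stable separatrix is stabilized if its $\alpha$-limit set is a hyperbolic repelling singularity or closed orbit.
\end{definition}

A stabilized separatrix remains stabilized under $C^1$ small perturbations.

\subsection{Divergence}

A \emph{box} for a saddle $\sigma$ of a smooth vector field $Y$ is a square $B=[-1,1]^2$, in a smooth chart centered at $\sigma$, on which
$$Y=\rho\,(x\partial_x-y\partial_y),\qquad \rho>0 .$$
Orbits enter $B$ through the two horizontal sides and leave through the two vertical sides. We call $h=xy$ the \emph{level}, and use it as the coordinate on each side.

If $Y$ preserves an area form near $\sigma$, then it is locally Hamiltonian. The Morse lemma, applied to the Hamiltonian, gives arbitrarily small boxes.

Let $\cC$ be the set of smooth vector fields whose singularities are hyperbolic and whose saddles all have boxes. Then $\cC\subset\fX^\infty_c(M)$. Boxes of different saddles are always chosen disjoint. The next lemma is proved in the Appendix.

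\begin{lemma}\label{l.jets}
\begin{itemize}
\item[(a)] A saddle of a $C^2$ vector field is $2$-conservative if and only if its divergence is zero.
\item[(b)] For finite $r$, the set $\cC$ is dense in $\fX^r_c(M)$.
\end{itemize}
\end{lemma}

\subsection{Perturbation of flows}

We need two kinds of perturbation. The first is the usual one in a flow box. Let $I$ be an arc transverse to $Y$, and let $g_t$ be a smooth family of diffeomorphisms of $I$, supported in a compact subset of its interior, with $g_0=\mathrm{id}$. By changing $Y$ inside a thin flow box which ends on $I$, we obtain a smooth family $Y_t$ with $Y_0=Y$ and the following property: an orbit entering the flow box which would have reached $I$ at $z$ now reaches it at $g_t(z)$. If $Y\in\cC$, then $Y_t\in\cC$.

The second kind is sliding.

\begin{lemma}\label{l.slide}
Let $B$ be a box for a saddle $\sigma$ of $Y$. There is a smooth family $Y_t$, defined for small $|t|$, such that $Y_0=Y$, the field $Y_t$ agrees with $Y$ near $\sigma$ and outside a compact subset of the interior of $B$, and:
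\begin{itemize}
\item[(a)] $\sigma$ is the only singularity of $Y_t$ in $B$, and its four local separatrices reach $\partial B$ at the four points of level $t$;
\item[(b)] an orbit which enters $B$ at a level $h\neq t$ leaves $B$ at the same level $h$;
\item[(c)] the exit side in \textup{(b)} depends only on the entry side and the sign of $h-t$, and the two signs give opposite exit sides.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth function $\chi$, supported in $(-\frac12,\frac12)^2$ and equal to $1$ near the origin. On $B$ set
$$H_t=xy+t\chi(x,y),\qquad Y_t=\rho\,\big(\partial_yH_t\;\partial_x-\partial_xH_t\;\partial_y\big).$$
The differential of $xy$ does not vanish on the support of $d\chi$. So for small $t$ the origin is the only critical point of $H_t$, and its critical value is $t$. The function $H_t$ is a first integral of $Y_t$, and it equals the level near $\partial B$. By continuity in $t$, the local separatrices still reach the four sides, and they do so at level $t$. This proves (a).

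Orbits of level $|h|\ge\frac14$ do not meet the support of $\chi$. For any other $h\ne t$, the component of $\{H_t=h\}$ through the entry point is a compact arc without singularities. The orbit runs along this arc to its other endpoint, which proves (b).

For a given entry side, the exit side is a locally constant function of $(h,t)$ on $\{h\neq t\}$. It is therefore constant on $\{h>t\}$ and on $\{h<t\}$. Taking $t=0$ gives (c).
\end{proof}

We say that $Y_t$ is obtained by \emph{sliding $\sigma$ to level $t$}. Several saddles can be slid at once, to independent levels, and sliding preserves $\cC$.

\begin{remark}\label{r.holonomy}
Suppose that some saddles have been slid. Consider a compact orbit segment of the new field, joining two transversals which lie outside the interiors of the boxes. The segment never enters a box at the level of its separatrices, for then it would converge to the saddle. By Lemma~\ref{l.slide}, the holonomy along the segment is a composition of holonomies of $Y$ outside the boxes and of maps which are the identity in the level coordinate. Hence \emph{this holonomy, and the part of the segment outside the boxes, do not change when the sliding levels are changed slightly}.
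\end{remark}

\begin{remark}\label{r.limit}
Near a saddle with eigenvalues $\lambda_s<0<\lambda_u$, an orbit entering at distance $d$ from the stable separatrix leaves at a distance comparable to $d^{\,|\lambda_s|/\lambda_u}$ from the unstable one. If the divergence $\lambda_s+\lambda_u$ is not zero, the holonomy thus has a power singularity at the separatrix. Moving the separatrix moves this singularity, and Remark~\ref{r.holonomy} fails.
\end{remark}

Sliding gives Theorem~\ref{main.C} at once.

\begin{proof}[Proof of Theorem~\ref{main.C}]
We may assume that $v$ does not already converge to $\sigma$. Take a box $B\subset V$ for $\sigma$. Then $v$ enters $B$ infinitely many times, at non-zero levels $h_1,h_2,\dots$ with $\liminf|h_n|=0$. Choose $n$ such that $|h_n|$ is as small as we wish and $|h_n|<|h_m|$ for all $m<n$.

Slide $\sigma$ to the level $t=h_n$. For $m<n$, the numbers $h_m-t$ and $h_m$ have the same sign. So the first $n-1$ passages through $B$ keep their entry and exit points. The $n$-th entry is at level $t$, and therefore lies on a stable separatrix of $\sigma$.
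\end{proof}

The main step towards Theorem~\ref{main.B} is the following proposition. Its proof occupies Section~\ref{s.stabilize}.

\begin{proposition}\label{p.stabilize}
Let $r$ be finite. Every vector field in $\cC$ is a $C^r$ limit of vector fields in $\cC$ all of whose unstable separatrices are stabilized.
\end{proposition}

\section{Proof of Proposition~\ref{p.stabilize}}\label{s.stabilize}

Give $\cC$ the $C^r$ topology. Let $\cN\subset\cC$ be an open neighborhood of the given vector field, small enough that singularities and separatrices have well-defined continuations on it. We use the same name for a separatrix and its continuations.

Choose a field in $\cN$ with the largest possible number of stabilized separatrices, counting both stable and unstable ones. These stay stabilized on an open neighborhood $\cU\subset\cN$ of that field. By maximality:
\begin{equation}\label{e.constant}
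\text{all vector fields in $\cU$ have the same stabilized separatrices.}
\end{equation}
We assume that some unstable separatrix $u$ is not stabilized on $\cU$, and derive a contradiction. Every perturbation below is taken small enough to stay in $\cU$.

\subsection{Cycles and chains}

A \emph{cycle} consists of distinct saddles $\sigma_1,\dots,\sigma_m$, with $m\ge1$, and saddle connections $e_i$ from $\sigma_i$ to $\sigma_{i+1}$, the indices being taken modulo $m$.

\begin{lemma}\label{l.cycle}
No vector field in $\cU$ has a cycle.
\end{lemma}

\begin{proof}
Suppose that $Y\in\cU$ has one, and let $B_i$ be a box for $\sigma_i$. Let $P_i$ be the holonomy along $e_i$, from the side by which $e_i$ first leaves $B_i$ to the side by which it last enters $B_{i+1}$. In level coordinates, $P_i$ is a local diffeomorphism fixing $0$. Put $P=P_m\circ\dots\circ P_1$.

After a perturbation in a flow box which preserves $e_1$, we have $|P'(0)|\ne1$. Statement \eqref{e.constant} concerns both kinds of separatrices, so we may reverse time and assume that $|P'(0)|<1$.

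By Lemma~\ref{l.slide}(c), there is a sign $\eta_i$ with the following property. Suppose that $\sigma_i$ is slid to a level $t_i$ of sign $\eta_i$. Then an orbit entering $B_i$ by the side of $e_{i-1}$, at a level $|h|<|t_i|$, leaves by the side of $e_i$. Slide each $\sigma_i$ in this way, taking $t_2,\dots,t_m$ small and then $t_1$ much smaller. By Remark~\ref{r.holonomy}, the maps $P_i$ are unchanged on a fixed neighborhood of $0$.

An orbit which leaves $B_1$ by the side of $e_1$, at a level $|h|\le|t_1|$, now goes once around the former cycle. It comes back to $B_1$ at level $P(h)$. Since $|P(h)|<|t_1|$, it leaves again by the side of $e_1$. Level $0$ therefore gives a hyperbolic attracting closed orbit, and this orbit attracts the unstable separatrix which leaves at level $t_1$. That separatrix is the continuation of $e_1$, which was not stabilized. This contradicts \eqref{e.constant}.
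\end{proof}

Let $\sigma_0$ be the saddle from which $u$ starts. A \emph{chain of length $k\ge1$} consists of distinct saddles $\sigma_0,\dots,\sigma_k$, saddle connections $e_i$ from $\sigma_{i-1}$ to $\sigma_i$ with $e_1=u$, and an unstable separatrix $v$ of $\sigma_k$. We call $v$ the \emph{end} of the chain. The chain of length $0$ is the saddle $\sigma_0$, with end $v=u$.

\begin{lemma}\label{l.end}
If $v$ is the end of a chain of some $Y\in\cU$, then $\omega(v)$ is neither a sink nor a closed orbit.
\end{lemma}

\begin{proof}
Suppose first that $\omega(v)$ is a closed orbit $\gamma$. Take a short transversal to $\gamma$, with coordinate $z$ vanishing on $\gamma$. We may assume that it misses the connections of the chain, and that $v$ meets it only while spiraling monotonically towards $\gamma$. Compose the return map with a diffeomorphism $g$ close to the identity such that $|g(z)|\le|z|$ and $g'(0)<1$. Then $\gamma$ becomes a hyperbolic attractor and still attracts $v$. (If $\gamma$ is one-sided, one checks this on the second return map.) The chain is preserved.

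So in both cases we may assume that $v$ is stabilized. If $k=0$, this is already a contradiction. Otherwise fix a point $p\in v$ outside the boxes. Slide $\sigma_1,\dots,\sigma_k$ to small levels. Choose their signs so that the orbit which enters the box of $\sigma_i$ along $e_i$, at level $0$, leaves along $e_{i+1}$, where $e_{k+1}=v$.

By Remark~\ref{r.holonomy}, the separatrix $u$ now follows the whole former chain outside the boxes and passes through $p$. For small sliding levels, $p$ lies in the basin of the continuation of the attractor. Hence $u$ is stabilized, a contradiction.
\end{proof}

From now on, $k$ is the largest length of a chain among all vector fields in $\cU$. The end of a chain of length $k$ cannot be a saddle connection, because it would either close a cycle or produce a longer chain. Together with Lemma~\ref{l.end}, this gives:
\begin{equation}\label{e.end}
\begin{gathered}
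\text{if $v$ is the end of a chain of length $k$ of a field in $\cU$,}\\
\text{then $\omega(v)$ is neither a singularity nor a closed orbit.}
\end{gathered}
\end{equation}

\subsection{Continuation of crossings}

\begin{lemma}\label{l.recurrent}
Let $Y\in\cU$, and let $v$ be an orbit such that $\omega(v)$ is neither a singularity nor a closed orbit. Then $\omega(v)$ contains a stable separatrix $s$ with $s\subset\alpha(s)$.
\end{lemma}

\begin{proof}
The field $Y$ has a saddle, so $M$ is not a minimal set. By (L1) and (L2), every minimal subset of $\omega(v)$ is a saddle.

Let $\Lambda\subset\omega(v)$ be a limit set which is not a single point. It contains a saddle, and by (L3) a stable separatrix of that saddle. If this separatrix is a connection, pass to the saddle where it starts, which also belongs to $\Lambda$, and repeat. By Lemma~\ref{l.cycle} the process stops. So $\Lambda$ contains a stable separatrix which is not a connection. Its $\alpha$-limit set is contained in $\Lambda$ and is not a single point.

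Starting from $\Lambda=\omega(v)$, we obtain stable separatrices $s_1,s_2,\dots$ in $\omega(v)$ with $s_{i+1}\subset\alpha(s_i)$. There are finitely many separatrices, so $s_i=s_j$ for some $i<j$. Then $s_i=s_j\subset\alpha(s_{j-1})\subset\dots\subset\alpha(s_i)$.
\end{proof}

Now let $(Y_t)_{t\in[0,t_0]}$ be a smooth family in $\cU$, and let $v_t$ be the continuation of an unstable separatrix. Let $\Sigma$ be a compact arc transverse to all the $Y_t$. Parametrize $v_t$ by time, from an initial point which depends smoothly on $t$ and precedes every intersection with $\Sigma$.

A \emph{crossing} is a pair $(\tau,z)$ such that $z=v_t(\tau)$ lies in the interior of $\Sigma$. By transversality, each crossing has a unique local continuation $(\tau(t),z(t))$.

\begin{lemma}\label{l.continue}
Suppose that $\omega(v_t)$ is never a singularity or a closed orbit. Suppose that a crossing has been continued over $[0,t_*)$, where $t_*\le t_0$, and that $z(t)$ stays in a compact subset of the interior of $\Sigma$. Then the continuation extends to $t_*$.
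\end{lemma}

\begin{proof}
Let $s\subset\omega(v_{t_*})$ be given by Lemma~\ref{l.recurrent}. Through a point of $s$, take a short transversal which is disjoint from $\Sigma$ and from the initial point of $v_{t_*}$. Since $s\subset\alpha(s)$, the separatrix $s$ meets this transversal in at least three interior points. Let $J$ be the subarc bounded by the outer two. Its interior contains a point of $\omega(v_{t_*})$, so $v_{t_*}$ crosses $J$ infinitely often.

For $t$ near $t_*$, the endpoints of $J$ continue as points of the stable separatrix $s$ of $Y_t$, and they bound an arc $J_t$. The separatrix $v_t$ is not a connection, so it avoids these endpoints. The two ends of the segment $v_t([0,\tau(t)])$ are not on $J_t$. Hence the number of intersections of this segment with $J_t$ is locally constant in $t$. It is therefore constant on some interval $(t_*-\varepsilon,t_*)$.

If $\tau(t_n)\to\infty$ along a sequence $t_n\uparrow t_*$, this number would tend to infinity. So $\tau(t)$ is bounded. Any accumulation point of $(\tau(t),z(t))$ is then a crossing for $Y_{t_*}$. By uniqueness, its local continuation extends the given one.
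\end{proof}

\subsection{End of the proof}

Take $Y\in\cU$ with a chain of length $k$. Let $v$ be the end of the chain, and let $B_i$ be a box for $\sigma_i$. By \eqref{e.end} and Lemma~\ref{l.recurrent}, $\omega(v)$ contains a stable separatrix $s$ with $s\subset\alpha(s)$. Let $\sigma$ be the saddle of $s$.

Suppose that $\sigma$ does not belong to the chain. Slide it as in the proof of Theorem~\ref{main.C}, so that $v$ becomes a connection ending at $\sigma$. By Remark~\ref{r.holonomy}, the connections $e_1,\dots,e_k$ survive. This contradicts \eqref{e.end}.

Hence $\sigma=\sigma_j$ for some $j$. Let $\Sigma$ be the side by which $s$ last enters $B_j$, with the level as its coordinate. The last entry point of $s$ is $0\in\Sigma$. Since $s$ is not a connection, $e_1,\dots,e_k$ avoid a neighborhood of this point.

We now slide the whole chain at once. Let $P_i$ be the holonomy along $e_i$ from $B_{i-1}$ to $B_i$, in level coordinates. Define local diffeomorphisms $\theta_0,\dots,\theta_k$ fixing $0$ by
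$$\theta_j(t)=t,\qquad \theta_i=P_i\circ\theta_{i-1}\quad(1\le i\le k).$$
Let $Y_t$ be obtained by sliding each $\sigma_i$ to the level $\theta_i(t)$. By Remark~\ref{r.holonomy}, there is $t_0>0$ such that for $|t|\le t_0$ the field $Y_t$ belongs to $\cU$ and still has the chain. So \eqref{e.end} applies to its end $v_t$, which leaves $B_k$ at the level $\theta_k(t)$.

Let $h(t)$ be the level of a continued crossing of $v_t$ with $\Sigma$. By Remark~\ref{r.holonomy}, near each value of $t$ we have
$$h(t)=Q(\theta_k(t)),$$
where $Q$ is a local diffeomorphism which does not depend on $t$. Hence $h'(t)$ never vanishes. Call a crossing of $v=v_0$ \emph{direct} if $h'(0)>0$, and \emph{reversed} if $h'(0)<0$. The holonomy of $Y$ along $v$ between two direct crossings preserves the orientation of $\Sigma$.

\medskip
\noindent\emph{Case 1: reversed crossings accumulate at $0\in\Sigma$.}
Choose one with $0<|h(0)|<t_0$. We treat $h(0)>0$; for $h(0)<0$ one argues in the same way with $t\in[-t_0,0]$.

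Continue this crossing for $t\ge0$. The function $h(t)$ is decreasing. It never equals $t$, because the point of level $t$ lies on a stable separatrix of $Y_t$. So as long as the continuation exists,
$$t<h(t)\le h(0).$$
By Lemma~\ref{l.continue}, it exists on all of $[0,t_0]$. This gives $t_0<h(0)$, a contradiction.

\medskip
\noindent\emph{Case 2: all crossings in some open arc $I\subset\Sigma$ around $0$ are direct.}
Here we return to $Y$ and use a twist. Shrink $I$ so that it misses $e_1,\dots,e_k$. The separatrix $s$ meets $I$ infinitely often. Follow $s$ backwards from $\sigma_j$, take the first three points where it meets $I$, and name them $q_1<q_2<q_3$. Since $q_2\in\omega(v)$, crossings of $v$ accumulate at $q_2$. After reversing the coordinate if necessary, they do so from the left.

Choose a smooth function $0\le\varphi\le1$, supported in $(q_1,q_3)$ and equal to $1$ near $q_2$. Put $g_t(z)=z+t\varphi(z)$. Let $Z_t$ be the corresponding perturbation of $Y$ in a thin flow box ending on $I$, and let $v_t$ now denote the continuation of $v$ for $Z_t$. Choose $t_1>0$ so small that, for $t\in[0,t_1]$:
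\begin{itemize}
\item $Z_t\in\cU$, and $\varphi=1$ on $[q_2-2t_1,q_2]$;
\item $q_1$ and $q_3$ continue as points $q_1(t),q_3(t)\in I$ of the stable separatrix $s$ of $Z_t$, and the interior of $J_t=[q_1(t),q_3(t)]$ contains $\supp\varphi$.
\end{itemize}
The forward orbit of $q_2$ can meet $I$ again only at $q_1$ or $q_3$. It therefore avoids the perturbation, and $q_2$ stays on $s$. The chain is also preserved. By \eqref{e.end}, $v_t$ avoids the three points $q_1(t)$, $q_2$ and $q_3(t)$.

Let $z_n(0)$ be the $n$-th crossing of $v$ with $J_0$. Its continuation cannot leave $J_t$, so by Lemma~\ref{l.continue} it is defined on all of $[0,t_1]$. No earlier crossing can appear or disappear through the endpoints. Thus $z_n(t)$ is the $n$-th crossing of $v_t$ with $J_t$.

Write $z_n(t)=g_t(w_n(t))$. An orbit which meets the support of the perturbation crosses $J_t$ immediately afterwards. Hence $w_1$ is constant, and for $n\ge2$ we have locally $w_n=Q_n(z_{n-1})$, where $Q_n$ is a holonomy of the unperturbed field $Y$. The derivative $Q_n'(z_{n-1}(t))$ is continuous in $t$ and never zero. It is positive at $t=0$, because all crossings in $I$ are direct. So it is always positive. Now $z_1'=\varphi(w_1)$, and for $n\ge2$,
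$$z_n'=g_t'(w_n)\,Q_n'(z_{n-1})\,z_{n-1}'+\varphi(w_n).$$
By induction, $z_n'\ge\varphi(w_n)\ge0$ for every $n$.

Choose $n$ with $q_2-t_1<z_n(0)<q_2$. The function $z_n$ is non-decreasing and never equals $q_2$, so it stays in $(q_2-t_1,q_2)$. Then $w_n(t)\in[q_2-2t_1,q_2]$, and so $z_n'\ge1$. This gives $z_n(t_1)\ge z_n(0)+t_1>q_2$, a contradiction.

\medskip
Both cases are impossible. Hence every unstable separatrix is stabilized on $\cU$, and Proposition~\ref{p.stabilize} follows. \qed

\section{Proof of Theorems~\ref{main.A} and~\ref{main.B}}

\begin{proof}[Proof of Theorem~\ref{main.B}]
Openness is classical, so we prove density. It is enough to treat finite $r$ and to find Morse--Smale approximations which belong to $\cC$. The case $r=\infty$ then follows, since $\cC\subset\fX_c^\infty(M)$.

Let $X\in\fX^r_c(M)$. If $M$ is a torus and $X$ has no singularity, Peixoto's theorem gives smooth Morse--Smale approximations without singularities, and these belong to $\cC$. In every other case, $M$ is not a minimal set for any smooth vector field near $X$.

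By Lemma~\ref{l.jets}(b) and Proposition~\ref{p.stabilize}, we can approximate $X$ by some $Y\in\cC$ whose unstable separatrices are all stabilized. Let $A$ be the union of the finitely many hyperbolic attractors to which they converge.

An orbit which starts very near a saddle either converges to it or follows one of its unstable separatrices for a long time. So there is a neighborhood $W$ of the saddles, with closure disjoint from $A$, which has the following property. For every vector field $C^1$ close to $Y$, each point of $W$ converges to a saddle or to the continuation of $A$. In particular, no closed orbit of such a field meets $W$.

Fix a smooth function $\psi$, supported in $W$ and equal to $1$ near the saddles. Let $Z_0$ be a smooth vector field, very close to $Y$, whose singularities and closed orbits are hyperbolic. Put
$$Z=Z_0+\psi\,(Y-Z_0).$$
Then $Z\in\cC$, the field $Z$ is $C^r$ close to $Y$, and its unstable separatrices are stabilized. We check that $Z$ is Morse--Smale.

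It has no saddle connection. Its closed orbits avoid $W$, so they are closed orbits of $Z_0$ and are hyperbolic.

By (L1), every limit set of $Z$ contains a singularity or a closed orbit. If a limit set contained a saddle without being reduced to it, then by (L3) it would contain an unstable separatrix. It would then contain a sink or a closed orbit, contrary to (L2). Hence every limit set is a singularity or a closed orbit.

Finally, suppose that $Z$ has an infinite sequence of distinct closed orbits. The set where they accumulate is compact, non-empty and invariant. By (L1) it contains a singularity or a closed orbit. It cannot contain a saddle, because closed orbits avoid $W$. It cannot contain a sink, a source or a hyperbolic closed orbit, because each of these has a neighborhood which meets no other closed orbit. So there are only finitely many closed orbits, and $Z$ is Morse--Smale.
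\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.A}]
By Lemma~\ref{l.jets}(a), the set of vector fields in the statement is $\fX^2_c(M)$. Apply Theorem~\ref{main.B} with $r=2$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{l.jets}}

\begin{proof}[Proof of Lemma~\ref{l.jets}]
(a) At a singularity $\sigma$, the divergence with respect to any area form is the trace of $DX(\sigma)$. So the condition is necessary.

Conversely, suppose that this trace is zero. Take coordinates centered at $\sigma$, and let $\Omega=e^{\ell}\,dx\wedge dy$ with $\ell$ linear. Then
$$\dv_\Omega X=\dv X+X(\ell).$$
This function vanishes at $\sigma$, and its differential there is $d(\dv X)_\sigma+\ell\circ DX(\sigma)$. Since $DX(\sigma)$ is invertible, we can choose $\ell$ so that the differential is zero.

(b) Let $\sigma$ be a saddle of $X\in\fX^r_c(M)$, and let $\Omega$ be an area form as in the definition. Choose smooth coordinates $z=(x,y)$, centered at $\sigma$, in which $\Omega=dx\wedge dy$. Let $T$ be the Taylor polynomial of $X$ of degree $r$. Then $\dv T$ is the Taylor polynomial of $\dv X$ of degree $r-1$, which is zero. So $T$ preserves area, and its saddle has a box.

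Take a smooth cut-off function $\chi$ equal to $1$ near the origin. Since $|D^i(X-T)(z)|=o(|z|^{r-i})$ for $0\le i\le r$, we have
$$\big\|\chi(z/\varepsilon)\,(X-T)\big\|_{C^r}\longrightarrow0\qquad\text{as }\varepsilon\to0 .$$
Thus $X-\chi(z/\varepsilon)(X-T)$ is $C^r$ close to $X$ and equals $T$ near $\sigma$. Do this at every saddle. Then approximate by a smooth vector field, leaving it unchanged near the saddles. The remaining singularities have positive determinant, and a small local perturbation makes each of them hyperbolic. No new singularity appears, because the singularities of $X$ are non-degenerate. The resulting vector field belongs to $\cC$.
\end{proof}

\end{document}
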